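\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}[section]
\newtheorem{fact}[claim]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[claim]{Definition}
\newtheorem{assumption}[claim]{Assumption}
\newtheorem{remark}[claim]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cs}{c^{\star}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Learning Halfspaces with Malicious Noise\\ over Every Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give algorithms that learn halfspaces in $\R^d$ with malicious noise over an \emph{arbitrary} distribution. All the learner knows about the distribution is a clean unlabeled sample, the resource used in recent work on fixed-distribution robust learning (Blanc 2026; Klivans et al.\ 2026).
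\begin{itemize}
\item[$\circ$] For every noise rate $\eta$, we achieve error $\eta/(1-\eta)+\eps$ in quasi-polynomial time, which is $d^{O(\log d)}$ for constant $\eps$. This error is optimal for deterministic hypotheses. Earlier efficient learners for constant $\eta$ require a structured distribution or a large margin.
\item[$\circ$] In polynomial time, we tolerate noise rate $d^{-a}$ for every constant $a>0$. The best known rate for arbitrary distributions was $\tilde O(1/d)$, due to Kearns and Li (SICOMP 1993).
\item[$\circ$] If learning parity with noise is subexponentially hard, no polynomial-time learner improves on error $\eta/(1-\eta)$ by a constant factor for $\eta\le 1/3$, even with randomized hypotheses. For the class of affine subspaces we attain this error in polynomial time. The optimal error of efficient learners for that class is therefore exactly twice the information-theoretic optimum.
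\end{itemize}
The main structural step is that, after a Forster transform, every halfspace admits a low-degree polynomial whose square is concentrated on one side of the halfspace. An adversary that can only add examples cannot hide such a square, and an eigenvector computation finds one that is just as useful.
\end{abstract}

\tableofcontents

\section{Introduction}

In Valiant's malicious noise model \cite{Val85}, each training example is replaced, with probability $\eta$, by one of an adversary's choosing. The statistical limits of this model are now understood. The best error of a deterministic hypothesis is $\eta/(1-\eta)$ \cite{KL93}. Randomized hypotheses can halve this and do no better \cite{CDFSS99}, and Blanc \cite{Bla26} recently attained the halved error with a number of samples linear in the VC dimension. These learners work over every distribution, but they rely on empirical risk minimization (ERM), which is NP-hard already for halfspaces. We study what survives when the learner has to do its own computation.

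\begin{center}
\emph{What error can efficient robust learners achieve over an arbitrary distribution?}
\end{center}

\head{Structured vs.\ arbitrary distributions.}
Halfspaces can be learned efficiently at constant noise rates over Gaussian and log-concave distributions \cite{KLS09,ABL17,DKS18} and over the uniform distribution on the hypercube \cite{CKSV25,KSTV26}. Those analyses use concentration and anticoncentration of the examples. Under a margin assumption, the known tolerable rates shrink almost linearly with the margin \cite{Ser03,LS11}. With no assumption, the best polynomial-time method we know of is still that of Kearns and Li \cite{KL93}: run a noise-free learner repeatedly until some run sees no corrupted example. For halfspaces in $\R^d$ and error $\eps$, this tolerates a noise rate of only $\tilde O(\eps/d)$. Servedio's recent survey \cite{Ser25} notes how hard it has been to improve on this generic bound.

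\head{Clean unlabeled data.}
Blanc \cite{Bla26} observed that a trusted \emph{unlabeled} sample lowers the optimal error under nasty noise, where the adversary may also choose which examples to replace. Klivans, Stavropoulos, Tikhonov, and Vasilyan \cite{KSTV26} made his learner efficient, given either an ERM oracle or low-degree approximators over a hypercontractive distribution. They point out that some restriction on the distribution is needed, since even label noise is intractable without one \cite{Dan16}.

We show that malicious noise behaves differently. Given a trusted unlabeled sample, no restriction on the distribution is needed, and neither is an oracle. The reason is that a malicious adversary effectively only adds examples. The unlabeled sample says how many clean examples each region should contain, so whatever the adversary adds shows up as a surplus.

\section{Our results}

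In this section the learner receives a labeled sample with $\eta$-malicious noise and an independent clean unlabeled sample, both from an unknown distribution $\D$ (Definition~\ref{def:model}). It is told $\eta$, or an upper bound on it, and must succeed with probability $1-\delta$. Our time bounds also bound the number of samples. They omit factors polynomial in $\log(1/\delta)$ and in the bit length of the examples. We take $d\ge 2$ and $\eps\in(0,1/2)$.

\subsection{Halfspaces}

\begin{theorem}[Halfspaces over every distribution]\label{thm:main}
There is an algorithm that learns halfspaces in $\R^d$ over any distribution with $\eta$-malicious noise and error at most $\frac{\eta}{1-\eta}+\eps$ in time
\[
(d/\eps)^{O(\log(d/\eps)\cdot\log(1/\eps))}.
\]
\end{theorem}

The hypothesis is deterministic, and its error matches the guarantee of ERM. No deterministic hypothesis does better, even when $\D$ is known. To see this, take two halfspaces that disagree only on a point of mass $\eta/(1-\eta)$, and let the adversary always supply that point with the wrong label. The two targets then produce the same data \cite{KL93}. We are not aware of an earlier quasi-polynomial time algorithm that has error below $0.49$ over arbitrary distributions at any constant noise rate, with or without unlabeled data.

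In polynomial time we can make the approximation ratio an arbitrarily small power of the dimension.

\begin{theorem}[Polynomial time]\label{thm:poly}
For every integer $t\ge1$ and $\eta\in(0,1/2)$, there is an algorithm that learns halfspaces in $\R^d$ over any distribution with $\eta$-malicious noise and error $O(d^{1/t}\cdot\eta\log(1/\eta))$ in time $d^{O(t)}\cdot\poly(1/\eta)$.
\end{theorem}

Thus for every constant $a>0$, error $\eps$ is achievable in time $\poly(d,1/\eps)$ at noise rate $\tilde\Omega(\eps/d^{a})$. Both theorems extend to any class that embeds into halfspaces. For example, for constant $\eps$, Theorem~\ref{thm:main} learns degree-$k$ polynomial threshold functions in $n$ variables in time $n^{O(k^2\log n)}$.

\subsection{Other concept classes}

The algorithm behind Theorem~\ref{thm:main} needs only one structural property of the class (Definition~\ref{def:witness}). We give two more applications. We identify an affine subspace with the function that is $-1$ on it and $+1$ elsewhere.

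\begin{theorem}[Subspaces and functions of halfspaces]\label{thm:other}
Error $\frac{\eta}{1-\eta}+\eps$ is achievable with $\eta$-malicious noise
\begin{enumerate}
\item for affine subspaces of $\R^d$, over any distribution, in time $\poly(d,1/\eps)$;
\item for targets $F(\sign\ip{w_1}{x},\dots,\sign\ip{w_k}{x})$ with $F$ any Boolean function and $w_i$ unit vectors, over any distribution on the unit ball on whose support $|\ip{w_i}{x}|\ge\gamma$ for all $i$, where $\gamma\le 1/2$, in time $(d/\gamma)^{O(k\log(1/\gamma)\log(k/\eps))}$.
\end{enumerate}
\end{theorem}

\subsection{The optimal error of efficient learners}

One might hope to combine these algorithms with the randomization of \cite{Bla26} and halve the error. In polynomial time this is impossible under a standard assumption about learning parity with noise (LPN). The best known algorithms for LPN take time $2^{O(k/\log k)}$ \cite{BKW03}.

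\begin{assumption}[Subexponential LPN]\label{as:lpn}
Let $a$ be uniform in $\{0,1\}^k$. Let $b=(-1)^{\ip{s}{a}}$ for a fixed, uniformly chosen $s\in\{0,1\}^k$, with $b$ flipped independently with probability $\nu$. For every constant $\nu\in(0,1/2)$, no algorithm running in time $2^{O(k^{0.6})}$ distinguishes samples $(a,b)$ from uniform samples with advantage $1/2$.
\end{assumption}

\begin{theorem}[Lower bounds]\label{thm:lb}
Let $\C$ be either halfspaces or affine subspaces in $\R^d$. Fix constants $\eta\in(0,1/3]$ and $\gamma\in(0,1/2)$. Under Assumption~\ref{as:lpn}, no $\poly(d)$-time learner for $\C$ achieves any of the following with probability $2/3$, even with randomized hypotheses.
\begin{enumerate}
\item Error $(1-\gamma)\cdot\frac{\eta}{1-\eta}$ with $\eta$-malicious noise, given clean unlabeled data.
\item Error $\frac12-\gamma$ with $\eta$-agnostic noise, over one explicit, efficiently samplable distribution.
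\item Error $\frac12-\gamma$ with $\eta$-malicious noise, given no unlabeled data.
\end{enumerate}
\end{theorem}

For affine subspaces and $\eta\le1/3$, Theorems~\ref{thm:other} and~\ref{thm:lb} determine the optimal error of polynomial-time learners: it is $\eta/(1-\eta)$. Parts 2 and 3 are variants of a result of Daniely \cite{Dan16}. We include them because they show that, for this class, neither the restriction to malicious noise nor the unlabeled data can be dropped.

\subsection{Broader observations and connections}

\head{Massart noise.}
An adversary that flips the label of each $x$ with some probability $\eta(x)\le\eta$ is a malicious adversary that leaves the distribution of $x$ unchanged. Against it, clean unlabeled data comes for free. Diakonikolas, Gouleakis, and Tzamos \cite{DGT19} learn halfspaces in that model over every distribution with error $\eta+\eps$, and there is strong evidence that polynomial-time learners cannot do better \cite{DK22,NT22,DKMR22}. Our theorems extend distribution-free learning to adversaries that may insert arbitrary points.

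\head{Malicious vs.\ nasty noise.}
Blanc, Huang, Malkin, and Servedio \cite{BHMS26} separated these two models in the fixed-distribution setting with a purpose-built cryptographic class. Their construction exploits the fact that added examples act as erasures rather than errors. Agnostic noise is a special case of nasty noise, so Theorems~\ref{thm:other} and~\ref{thm:lb} give such a separation for affine subspaces, under Assumption~\ref{as:lpn}.

\head{What remains open.}
We do not know whether Theorem~\ref{thm:main} can be made to run in polynomial time for constant $\eta$. We also do not know whether time $d^{O(\log d)}$ suffices to beat error $\eta/(1-\eta)$, or whether Theorems~\ref{thm:main} and~\ref{thm:poly} hold without unlabeled data. The lower bounds in Theorem~\ref{thm:lb} stop just short of that running time (Remark~\ref{rem:time}).

\section{Technical overview}

\subsection{Learning with error $\eta/(1-\eta)$}

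Scale the labeled data so that its clean part has mass $1$. The whole dataset then has mass about $1+\eta/(1-\eta)$. Let $P^y(R)$ be the mass of the examples in a region $R$ that carry label $y$.

\head{Step 1: Cover the space with full regions.}
Call $R$ \emph{full} for the label $y$ if $P^y(R)\ge(1-\eps)\D(R)$. The unlabeled sample lets us check this. A full region need not be mostly labeled $y$ by the target, but the adversary must have paid for any shortfall. Suppose we partition the space into full regions and give each one its label. The resulting hypothesis agrees with mass $1-\eps$ of the data. It therefore disagrees with mass at most $\eta/(1-\eta)+\eps$, and this includes all of its mistakes on clean examples. So it is enough to find one full region of noticeable mass, remove it, and repeat, in the manner of \cite{Riv87,BFKV98,DGT19}.

\head{Step 2: Some square lives on one side of the target.}
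Each side of the target halfspace is full, but we cannot search over halfspaces. Instead we look for a polynomial $r$ such that a $1-\eps$ fraction of $\E_{\D}[r^2]$ comes from points with a single label $y$. Since $r^2\ge0$, added examples can only increase $P^y(r^2)$, and hence $P^y(r^2)\ge(1-\eps)\E_\D[r^2]$.

To build $r$, we apply a Forster transform \cite{For02}, which was brought to noisy halfspace learning in \cite{DKT21}. Afterwards the margin $z$ of the target satisfies $|z|\le1$ and $\E[z^2]\ge1/\poly(d)$. Only $O(\log(d/\eps))$ dyadic scales of $z$ then matter. We use the polynomial from Newman's rational approximation of $|z|$ \cite{New64}, whose roots are placed geometrically on the negative axis (see \cite{BRS95,KS08} for its use in complexity and learning). It is much smaller at $-z$ than at $z$ on all of those scales at once. We multiply it by $z$ to suppress the points whose margin is smaller still. Either this polynomial or its reflection works. We do not approximate the halfspace, and the square may be concentrated on a very rare set.

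\head{Step 3: Find a square with an eigenvector computation.}
The quantity $P^y(r^2)-(1-\eps)\E_\D[r^2]$ is a quadratic form in the coefficients of $r$, so we can maximize it. The maximizer may have nothing to do with the target. This does not matter, because some superlevel set of its square is full, which is all that Step 1 asks for.

\subsection{Learning in polynomial time, overview of Theorem~\ref{thm:poly}}

Squares of constant degree are too weak to be concentrated on one side, so we use them only to look for surplus. If some square has noticeably more mass on the labeled data than on the unlabeled data, we set aside the region responsible. This resembles the spectral filters of \cite{KLS09,DKS18,KSTV25}, except that it needs no tail bounds. Otherwise, the even moments of $z$ on the added examples are small compared with those under $\D$.

The signal that we want is an odd moment $\E|z|^{2s+1}$. For heavy-tailed $z$ this can be far below the geometric mean of its two even neighbors. However, the ratios of consecutive moments are increasing and lie between $1/\poly(d)$ and $1$. For some $s<t$ the loss is therefore only $O(d^{1/t})$. For that $s$, the polynomial $z^{2s+1}$ has negative value under the leaky ReLU loss of \cite{Byl94,DGT19}, and minimizing this convex loss yields a region that we can label accurately.

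\section{Preliminaries and notation}

\noindent\textbf{Basic notation.}
We set $\sign(0)=1$, and $\|\cdot\|$ is the Euclidean norm. A halfspace is a function $x\mapsto\sign(\ip{w}{x}+w_0)$. For a finite measure $\mu$ we write $\mu(f)$ for $\int f\,d\mu$. For a multiset $W$ we write $\E_W$ for the average over $W$. The identity $f=\int_0^1\one[f>\theta]\,d\theta$ gives the following.

\begin{fact}[Thresholding]\label{fact:threshold}
Let $\mu$ be a finitely supported signed measure and let $f$ take values in $[0,1]$. If $\mu(f)\ge\tau$, then $\mu(\{f>\theta\})\ge\tau$ for some $\theta\in[0,1)$. Such a $\theta$ can be found by sorting.
\end{fact}

\head{Learning models.}
The error of a hypothesis $h$ is $\Pr_{x\sim\D}[h(x)\ne\cs(x)]$, where $\cs$ is the target. For randomized $h$, the probability includes the randomness of $h$.

\begin{definition}[Malicious noise with unlabeled data]\label{def:model}
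The learner receives $n$ labeled examples. Each is, independently with probability $1-\eta$, a clean example $(x,\cs(x))$ with $x\sim\D$. The others are chosen by an adversary. The learner also receives $n$ independent unlabeled examples from $\D$.
\end{definition}

Our upper bounds hold even if the adversary sees both samples before choosing its examples. In $\eta$-agnostic noise, the labeled examples are i.i.d.\ with $x\sim\D$ and $\Pr[y\ne\cs(x)]\le\eta$.

Each algorithm fixes an integer $m\le n$ such that, with probability $1-\delta/2$, at least $m$ labeled examples are clean. We call the first $m$ clean examples the \emph{core}; they are i.i.d. Give every labeled example weight $1/m$, and write the resulting measure as
\[
P=C+X,\qquad \text{$C$ the core and $X$ the rest.}
\]
The measure $C$ has mass $1$ and $X$ has mass $\kappa:=n/m-1$. The learner knows $P$ but not this decomposition. We write $P^y$ for the part of $P$ with label $y$, and $U$ for the empirical distribution of the unlabeled sample. For every $f\ge0$,
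\begin{equation}\label{eq:dominate}
P^y(f)\ \ge\ C\big(f\cdot\one[\cs=y]\big).
\end{equation}

\head{Uniform convergence.}
A \emph{feature family of size $N\ge d$} is a family of maps $\varphi$ from the domain to the unit ball of $\R^N$. We require that one algorithm evaluates every $\varphi$ in the family from $\poly(N)$ real parameters, using $\poly(N)$ arithmetic operations and comparisons. A \emph{basic region} is a set $\{x:\ip{v}{\varphi(x)}>\theta\}$. A set is \emph{$T$-simple} if it can be built from basic regions and $\{\cs=1\}$ using at most $T$ unions, intersections, and complements, where intermediate results may be reused. A $[0,1]$-valued function $f$ is $T$-simple if every set $\{f>\theta\}$ with $\theta\ge 0$ is.

\begin{claim}[Representative samples]\label{claim:rep}
Fix a feature family of size $N$. If $m\ge\poly(N,T,1/\rho,\log(1/\delta))$, then with probability $1-\delta/2$, for every $T$-simple set or function $f$, the quantities $C(f)$, $U(f)$, and $\D(f)$ are within $\rho$ of one another.
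\end{claim}

\begin{proof}
Goldberg and Jerrum \cite{GJ95} show that if membership in the sets of a class can be decided from $p$ real parameters with $q$ arithmetic operations and comparisons, then the class has VC dimension $O(pq)$. So basic regions have VC dimension $\poly(N)$. A $T$-simple set combines $O(T)$ of them in one of $2^{O(T\log T)}$ ways. By Sauer's lemma, $T$-simple sets have VC dimension $\poly(N,T)$. The VC theorem gives the claim for sets. Integrating over $\theta$ gives it for functions.
\end{proof}

\head{Forster transforms.}
The algorithm of Diakonikolas, Tzamos, and Kane \cite{DTK23} either computes an approximate Forster transform or finds a proper subspace containing more than its proportional share of the points. Recursing into that subspace gives the following (see also \cite{DKT21}).

\begin{fact}[Forster transform \cite{DKT21,DTK23}]\label{fact:forster}
Let $W$ be a finite nonempty multiset of nonzero points in $\R^d$. In randomized polynomial time we can find a subspace $V$ of dimension $k\ge1$ containing at least a $k/d$ fraction of $W$, and an invertible linear map $A:V\to\R^k$, such that for every unit vector $u\in\R^k$,
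\[
\E_{W\cap V}\left[\frac{\ip{u}{Ax}^2}{\|Ax\|^2}\right]\ge\frac1{2k}.
\]
\end{fact}

The output can be verified, so we ignore the failure probability of this procedure.

\section{A covering algorithm}\label{sec:cover}

This section carries out Steps 1 and 3 of the overview for any class with the following property.

\begin{definition}[Witnesses]\label{def:witness}
A class $\C$ has \emph{$(\eps,\tau)$-witnesses of size $N$} if there is a feature family of size $N$ as follows. Given a finite nonempty multiset $W$ of points, we can find in time $\poly(N,|W|)$ a map $\varphi$ in the family such that, for every $c\in\C$, some label $y$ and some $v$ with $\|v\|\le1$ satisfy
\[
\E_{W}\Big[\ip{v}{\varphi(x)}^2\cdot\big(\one[c(x)=y]-(1-\eps)\big)\Big]\ \ge\ \tau.
\]
Under a margin assumption, we require this only for those $c$ that have the stated margin on $W$.
\end{definition}

\begin{theorem}[Witnesses suffice]\label{thm:cover}
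Let $\eps\le1/10$. If $\C$ has $(\eps,\tau)$-witnesses of size $N$, then it can be learned with $\eta$-malicious noise and error $\frac{\eta}{1-\eta}+O(\eps)$ in time $\poly(N,1/\tau,1/\eps)$.
\end{theorem}

\begin{framed}
\noindent\textsc{Cover}$(P,U,\eps,\tau)$:
\begin{enumerate}
\item Let $S$ be the whole domain.
\item While $U(S)>\eps$:
\begin{enumerate}
\item[(i)] Compute the map $\varphi$ of Definition~\ref{def:witness} for the unlabeled points in $S$.
\item[(ii)] For $y\in\{\pm1\}$, form the matrix $B_y=P^y(\one_S\varphi\varphi^\top)-(1-\eps)U(\one_S\varphi\varphi^\top)$. Approximate its top eigenvector to find $y$ and $\|v\|\le1$ with $v^\top B_yv\ge\tau\eps/4$. If none is found, fail.
\item[(iii)] Find $\theta\ge0$ such that $R=S\cap\{\ip{v}{\varphi}^2>\theta\}$ satisfies $P^y(R)\ge(1-\eps)U(R)+\tau\eps/4$.
\item[(iv)] Give $R$ the label $y$, and replace $S$ by $S\setminus R$.
\end{enumerate}
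\item Give $S$ the label $+1$ and output the resulting hypothesis $h$.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We may assume $\eta\le1/2$, since otherwise the bound exceeds $1$. Take $m=\lfloor(1-\eta-\eps)n\rfloor$. For $n$ large enough, Hoeffding's inequality shows that the core exists with probability $1-\delta/2$. We also have $\kappa\le\frac{\eta}{1-\eta}+O(\eps)$ and $1+\kappa\le3$.

Step (iii) is possible whenever step (ii) succeeds, by Fact~\ref{fact:threshold}. The regions $R$ are disjoint and each has $P(R)\ge\tau\eps/4$. So there are at most $12/(\tau\eps)$ rounds, whatever the data. Every set and function used below is therefore $T$-simple for some $T=O(1/(\tau\eps))$. We choose $n$ so that Claim~\ref{claim:rep} applies with this $T$ and $\rho=\tau\eps/2$, and we assume that its conclusion holds.

\head{The algorithm does not fail.}
Consider a round. Let $y$ and $v$ be given by Definition~\ref{def:witness} for $\cs$, and set $q=\one_S\ip{v}{\varphi}^2$, which takes values in $[0,1]$. By \eqref{eq:dominate} and Claim~\ref{claim:rep},
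\[
v^\top B_yv=P^y(q)-(1-\eps)U(q)\ \ge\ U\big(q\cdot\one[\cs=y]\big)-\rho-(1-\eps)U(q)\ \ge\ \tau\, U(S)-\rho\ \ge\ \frac{\tau\eps}2.
\]
Approximating the top eigenvalue to within $\tau\eps/4$ therefore succeeds in step (ii).

\head{The hypothesis is accurate.}
Let $R_1,R_2,\ldots$ be the regions found, with labels $y_1,y_2,\ldots$. The $P$-mass of the examples on which $h$ agrees with the given label is at least
\[
\sum_jP^{y_j}(R_j)\ \ge\ (1-\eps)\sum_jU(R_j)\ \ge\ (1-\eps)^2.
\]
So $h$ disagrees with examples of total mass at most $1+\kappa-(1-\eps)^2\le\kappa+2\eps$. These include all core examples that $h$ misclassifies. Hence $\D(\{h\ne\cs\})\le\kappa+2\eps+\rho\le\frac{\eta}{1-\eta}+O(\eps)$.
\end{proof}

\begin{remark}[Unknown noise rate]
Here the learner need not be told $\eta$. It can try $m=n,n-1,\ldots$ and keep the first run that does not fail. This happens no later than the value of $m$ used above. A larger $m$ only shrinks $P$, so the regions found by an earlier run also satisfy the inequality in step (iii) for that value of $m$. The accuracy analysis is unchanged.
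\end{remark}

\section{Constructing witnesses: Proof of Theorems~\ref{thm:main} and~\ref{thm:other}}

For halfspaces and affine subspaces, we append a coordinate equal to $1$ to every point and write $d$ for the new dimension. All points are then nonzero, and all targets are homogeneous. Throughout, let
\[
\sigma:=\frac1{2d^2}.
\]
Given a multiset $W$, compute $V$ and $A$ from Fact~\ref{fact:forster}. For $x\in V$, let $\tilde x=Ax/\|Ax\|_1$, padded with zeros to length $d$. (The $\ell_1$ norm avoids square roots.) Define
\[
\varphi_t(x)=\begin{cases}2^{-t}\,(1,\tilde x)^{\otimes t}&\text{if }x\in V,\\ 0&\text{otherwise.}\end{cases}
\]
As $V$ and $A$ vary, these maps form a feature family of size $(d+1)^t$. The first ingredient is that the target has a noticeable margin in these coordinates.

\begin{claim}[The margin after a Forster transform]\label{claim:chart}
For every $w\in\R^d$ there is a function $z:V\to[-1,1]$ with the following properties.
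\begin{enumerate}
\item If $\ip{w}{\cdot}$ vanishes on $V$, then $z\equiv1$. Otherwise, $z(x)$ is a positive multiple of $\ip{w}{x}$ at every nonzero $x\in V$. In both cases, $\sign(z(x))=\sign\ip{w}{x}$.
\item $\E_W[\one_V\cdot z^2]\ge\sigma$.
\item If $r(z)=\prod_{i=1}^t(a_i+b_iz)$ with all $|a_i|,|b_i|\le1$, then some $v$ with $\|v\|\le1$ satisfies $\ip{v}{\varphi_t(x)}=4^{-t}r(z(x))$ on $V$.
\end{enumerate}
\end{claim}

The second ingredient is Newman's polynomial.

\begin{claim}[A lopsided polynomial]\label{claim:newman}
For integers $L,s\ge1$, let $\psi(z)=\prod_{j=0}^L(2^{-j}+z)^s$. Then $\psi$ is increasing on $[0,1]$ and $\psi(0)\ge2^{-L\deg\psi}$. Moreover, $|\psi(-z)|\le\psi(z)$ for $z\in[0,1]$, and
\[
|\psi(-z)|\le3^{-s}\,\psi(z)\qquad\text{for }z\in[2^{-L},1].
\]
\end{claim}

We first derive the two theorems, and then prove these claims in Section~\ref{sec:claims}. By rescaling $\eps$, it suffices in each case to supply witnesses for Theorem~\ref{thm:cover}.

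\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be the least integer for which $\gamma:=2^{-L}$ satisfies $\gamma^2\le\eps\sigma/8$. Let $s$ be the least integer with $9^{-s}\le\eps/2$. Set $r(z)=z\,\psi(z)$, which has degree
\[
t=1+(L+1)s=O(\log(d/\eps)\log(1/\eps)).
\]
We use the map $\varphi_t$. Fix a halfspace $c$ and take $z$ from Claim~\ref{claim:chart}. For each label $y$, let $q_y(x)=r(y\,z(x))^2$ on $V$, and let $q_y(x)=0$ off $V$. At each $x\in V$, writing $z=z(x)$,
\[
\Gamma(x):=\sum_{y\in\{\pm1\}}q_y(x)\big(\one[c(x)=y]-(1-\eps)\big)=\eps\,r(|z|)^2-(1-\eps)\,r(-|z|)^2.
\]
If $|z|\ge\gamma$, Claim~\ref{claim:newman} gives $\Gamma(x)\ge\frac\eps2z^2\psi(|z|)^2\ge\frac\eps2z^2\psi(\gamma)^2$. If $|z|<\gamma$, it gives $\Gamma(x)\ge-\gamma^2\psi(\gamma)^2$. In both cases,
\[
\Gamma(x)\ \ge\ \psi(\gamma)^2\Big(\frac\eps2z^2-2\gamma^2\Big).
\]
Averaging over $W$ and using part 2 of Claim~\ref{claim:chart},
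\[
\E_W[\one_V\Gamma]\ \ge\ \psi(\gamma)^2\Big(\frac{\eps\sigma}2-2\gamma^2\Big)\ \ge\ \gamma^{2t}\cdot\frac{\eps\sigma}4.
\]
One of the two labels $y$ contributes at least half of this. By part 3 of Claim~\ref{claim:chart}, $16^{-t}q_y=\ip{v}{\varphi_t}^2$ for some $\|v\|\le1$. So halfspaces have $(\eps,\tau)$-witnesses with
\[
\tau=(\gamma/4)^{2t}\cdot\eps\sigma/8\qquad\text{and}\qquad N=(d+1)^t.
\]
Both $N$ and $1/\tau$ are at most $(d/\eps)^{O(t)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
For part 1 we use $\varphi_1$. Let $H$ be the target subspace. If $V\subseteq H$, take $w=0$ and $y=-1$. Otherwise take $y=1$ and a vector $w$ orthogonal to $H$ but not to $V$. In both cases, the function $z$ of Claim~\ref{claim:chart} is nonzero only at points labeled $y$. Hence $z^2/16$ is a witness with $\tau=\eps\sigma/16$.

For part 2 no transform is needed, and we use $\varphi(x)=2^{-t}(1,x)^{\otimes t}$. Take $L=\lceil\log_2(1/\gamma)\rceil$, the least $s$ with $9^{-s}\le\eps/(4k)$, and $t=k(L+1)s$. For $b\in\{\pm1\}^k$, let
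\[
q_b(x)=\prod_{i=1}^k\psi\big(b_i\ip{w_i}{x}\big)^2.
\]
Fix $x\in W$ and let $b^\star$ be its sign pattern. By Claim~\ref{claim:newman},
\[
\sum_{b\ne b^\star}q_b(x)\ \le\ \big((1+9^{-s})^k-1\big)\,q_{b^\star}(x)\ \le\ \frac\eps2\, q_{b^\star}(x).
\]
Since $c(x)=F(b^\star)$, it follows that
\[
\sum_bq_b(x)\big(\one[c(x)=F(b)]-(1-\eps)\big)\ \ge\ \eps\,q_{b^\star}(x)-\sum_{b\ne b^\star}q_b(x)\ \ge\ \frac\eps2\cdot2^{-2Lt}.
\]
After averaging over $W$, some $b$ contributes at least a $2^{-k}$ fraction of this. As in the proof of Claim~\ref{claim:chart} below, $16^{-t}q_b=\ip{v}{\varphi}^2$ for some $\|v\|\le1$. This is a witness for the label $F(b)$ with $N=(d+1)^t$ and $\tau=\eps\gamma^{O(t)}$.
\end{proof}

\subsection{Proofs of Claims~\ref{claim:chart} and~\ref{claim:newman}}\label{sec:claims}

\begin{proof}[Proof of Claim~\ref{claim:chart}]
If $\ip{w}{\cdot}$ vanishes on $V$, take $z\equiv1$. Part 2 then holds because $V$ contains at least a $1/d$ fraction of $W$. Otherwise, since $A$ is invertible, there is a nonzero $w'\in\R^k$ with $\ip{w}{x}=\ip{w'}{Ax}$ on $V$. Take $z(x)=\ip{w'}{\tilde x}/\|w'\|$. This gives part 1, and $|z|\le\|\tilde x\|\le1$. Using $\|Ax\|_1^2\le k\|Ax\|^2$ and Fact~\ref{fact:forster},
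\[
\E_W[\one_Vz^2]\ \ge\ \frac kd\cdot\frac1{2k}\cdot\frac1k\ \ge\ \sigma.
\]
In both cases, $z(x)=\ip{u}{(1,\tilde x)}$ for a unit vector $u$. So each factor $a_i+b_iz(x)$ equals $\ip{u_i}{(1,\tilde x)}$ for some $u_i$ with $\|u_i\|\le2$. Part 3 follows with $v=2^{-t}\,u_1\otimes\cdots\otimes u_t$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:newman}]
On $[0,1]$, each factor $2^{-j}+z$ is increasing, is at least $2^{-L}$, and is at least $|2^{-j}-z|$. If $z\in[2^{-L},1]$, then $2^{-j}\le z\le2\cdot2^{-j}$ for some $j\in\{0,\ldots,L\}$. For this $j$, we have $|2^{-j}-z|\le\frac13(2^{-j}+z)$.
\end{proof}

\section{Learning in polynomial time: Proof of Theorem~\ref{thm:poly}}

We may assume $\eta\le1/4$. Take $m=\lceil(1-2\eta)n\rceil$, so that $\kappa\le4\eta$. For $n$ large enough, the core exists with probability $1-\delta/2$. We use the maps $\varphi=\varphi_{2t}$ and the parameters
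\[
K=\sigma^{-1/(2t)}=O(d^{1/t}),\qquad \beta=16^{-t},\qquad \mu=\beta^2\sigma^{2t+1}\eta,\qquad \tau=\rho=\eta\mu/4.
\]
The algorithm below takes $O(\log(1/\eta)/\tau)$ steps. We assume the conclusion of Claim~\ref{claim:rep} with this $\rho$ and with $T$ a large enough multiple of the number of steps. Each step applies the following claim.

\begin{claim}[Defer or label]\label{claim:step}
Let $S$ be a set with $U(S)>\eta$ that was built in earlier steps. Let $\xi\ge\eta$ be such that $\lambda:=4K\xi\le1/2$. In time $\poly(d^t,1/\eta,n)$ we can find a region $R\subseteq S$ with $P(R)\ge\tau$, obtained from $S$ and two basic regions, of one of two kinds.
\begin{enumerate}
\item A \emph{deferred} region, which satisfies $P(R)\ge(1+\xi)U(R)$.
\item A \emph{labeled} region, on which a classifier $\sign\ip{v}{\varphi}$ disagrees with examples of $P$-mass at most $\lambda P(R)$.
\end{enumerate}
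\end{claim}

We prove the claim in Section~\ref{sec:step}, after using it.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $\xi_j=2^j\eta$. Let $J$ be the least $j\ge0$ with $4K\xi_j>1/2$, so that $J\le\log_2(1/\eta)$. Let $S_0$ be the whole domain. For $j=0,\ldots,J-1$, stage $j$ proceeds as follows.
\begin{enumerate}
\item Start with $S=S_j$. While $U(S)>\eta$, apply Claim~\ref{claim:step} with $\xi=\xi_j$ and remove the resulting region from $S$.
\item On each labeled region, let $h$ be its classifier. On what remains of $S$, let $h=1$.
\item Let $S_{j+1}$ be the union of the regions deferred in this stage.
\end{enumerate}
Finally, let $h=1$ on $S_J$. Since $P$ has mass at most $2$, each stage has at most $2/\tau$ steps. The total time is $d^{O(t)}\poly(1/\eta)$.

Every $T$-simple set $G$ satisfies
\[
P(G)-U(G)\le X(G)+\rho\le5\eta.
\]
The regions deferred in stage $j$ are disjoint, so $\xi_jU(S_{j+1})\le P(S_{j+1})-U(S_{j+1})\le5\eta$. Together with $U(S_0)=1$, this gives
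\[
U(S_j)\le\frac{10\eta}{\xi_j}\quad\text{for }j\le J,\qquad\text{and}\qquad P(S_j)\le\frac{15\eta}{\xi_j}\quad\text{for }j<J.
\]
We now count the mistakes of $h$ on the core. In the labeled regions of stage $j$, they have mass at most $4K\xi_j\cdot P(S_j)\le60K\eta$. The remainder of stage $j$ has core mass at most $\eta+\rho\le2\eta$. The final set has $C(S_J)\le10\eta/\xi_J+\rho\le81K\eta$. Summing, $C(\{h\ne\cs\})=O(K\eta\log(1/\eta))$. By Claim~\ref{claim:rep}, the same bound holds under $\D$.
\end{proof}

\subsection{Proof of Claim~\ref{claim:step}}\label{sec:step}

Compute $V$, $A$, and $\varphi$ for the unlabeled points in $S$. Form the matrix
\[
B=P(\one_S\varphi\varphi^\top)-(1+\xi)\,U(\one_S\varphi\varphi^\top),
\]
and approximate its top eigenvalue to within $\tau$. If this produces $\|v\|\le1$ with $v^\top Bv\ge\tau$, then Fact~\ref{fact:threshold} yields a region $R=S\cap\{\ip{v}{\varphi}^2>\theta\}$ with $P(R)\ge(1+\xi)U(R)+\tau$. We return it as a deferred region. Otherwise,
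\begin{equation}\label{eq:nosurplus}
v^\top Bv\le2\tau\qquad\text{for all }\|v\|\le1,
\end{equation}
and we will find a labeled region. Let $z$ be the function of Claim~\ref{claim:chart} for the target. For the rest of the proof, all integrals are restricted to $S\cap V$. For $0\le j\le2t$, the function $\beta z^j$ has the form $\ip{v}{\varphi}$ with $\|v\|\le1$. Let $M_j=U(|z|^j)$.

\head{Some odd moment is comparable to its neighbors.}
By Cauchy--Schwarz, the ratios $r_j=M_{j+1}/M_j$ are nondecreasing. They are at most $1$ because $|z|\le1$. Also $M_0\ge M_1\ge M_2\ge\sigma U(S)\ge\sigma M_0$, so $r_0\ge\sigma$. This has two consequences. First, $M_j\ge\sigma^jM_0\ge\sigma^{j+1}\eta$, and hence
\begin{equation}\label{eq:momentlb}
\beta^2M_j\ge\mu\qquad\text{for all }j\le2t.
\end{equation}
Second, $\prod_{s=0}^{t-1}r_{2s+1}/r_{2s}\le r_{2t-1}/r_0\le1/\sigma$. So some $s<t$ has $r_{2s+1}/r_{2s}\le K^2$, that is,
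\begin{equation}\label{eq:pigeon}
\sqrt{M_{2s}M_{2s+2}}\le K\cdot M_{2s+1}.
\end{equation}

\head{The added examples contribute little to this moment.}
For $j\le t$, apply \eqref{eq:nosurplus} to the vector representing $\beta z^j$. Using $X=P-C$ and Claim~\ref{claim:rep},
\[
X(\beta^2z^{2j})\ \le\ P(\beta^2z^{2j})-U(\beta^2z^{2j})+\rho\ \le\ \xi\beta^2M_{2j}+2\tau+\rho\ \le\ 2\xi\beta^2M_{2j}.
\]
The last step uses $2\tau+\rho\le\eta\mu$, $\eta\le\xi$, and \eqref{eq:momentlb}. Since $X$ is a nonnegative measure, Cauchy--Schwarz and \eqref{eq:pigeon} give
\begin{equation}\label{eq:oddmoment}
X(|z|^{2s+1})\ \le\ 2\xi\sqrt{M_{2s}M_{2s+2}}\ \le\ \frac\lambda2M_{2s+1}.
\end{equation}

\head{A convex program finds the region.}
For $\|v\|\le1$ and $p=\ip{v}{\varphi}$, define
\[
\Lambda(v)=\int|p(x)|\cdot\big(\one[y\ne\sign(p(x))]-\lambda\big)\,dP(x,y).
\]
As $\lambda\le1/2$, the integrand equals $\max\{-\lambda\,yp(x),\,-(1-\lambda)\,yp(x)\}$. So $\Lambda$ is convex. Consider $p=\beta z^{2s+1}$. It classifies every core example in $V$ correctly, and each other example contributes at most $|p(x)|$. By Claim~\ref{claim:rep}, \eqref{eq:oddmoment}, and \eqref{eq:momentlb}, its value is at most
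\[
-\lambda\,C(|p|)+X(|p|)\ \le\ -\lambda(\beta M_{2s+1}-\rho)+\frac\lambda2\beta M_{2s+1}\ \le\ -\frac{\lambda\mu}4\ \le\ -4\tau,
\]
where the last step uses $\lambda\ge4\eta$. We can therefore find in polynomial time some $v$ with $\Lambda(v)\le-\tau$. Let $p=\ip{v}{\varphi}$ for this $v$. Apply Fact~\ref{fact:threshold} to $|p|$ and the signed measure $(\lambda-\one[y\ne\sign(p)])\,dP$. This gives a region $R=S\cap\{|p|>\theta\}$ on which $\sign(p)$ disagrees with mass at most $\lambda P(R)-\tau$. In particular $P(R)\ge\tau$, and we return $R$ as a labeled region. \qed

\section{Impossibility results: Proof of Theorem~\ref{thm:lb}}

We reduce from Assumption~\ref{as:lpn} with $\nu=\min\{\eta,\gamma\}/4$. We may assume $s\ne0$. Let $\mathsf{Odd}$ and $\mathsf{Even}$ be the uniform distributions on the points $a\in\{0,1\}^k$ where $\ip{s}{a}$ is odd and even, respectively.

\head{The construction.}
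Following Daniely \cite{Dan16}, we interpolate parity on the likely Hamming weights. Let $\Delta=\sqrt{k\ln(4/\nu)/2}$, and define
\[
g(a)=\prod_{\substack{j\text{ odd}\\ |j-|s|/2|\le\Delta}}\big(\ip{s}{a}-j\big),\qquad c(a)=\begin{cases}-1&\text{if }g(a)=0,\\ 1&\text{otherwise,}\end{cases}
\]
where $|s|$ is the Hamming weight of $s$. Then $c=1$ on every even point. By Hoeffding's inequality, $\Pr_{a\sim\mathsf{Odd}}[c(a)=1]\le\nu$.

Map each $a$ to the vector of its multilinear monomials of degree at most $2\Delta+2$. This vector has dimension $d=2^{O(\sqrt k\log k)}$. In these coordinates, $c$ is the affine subspace $\{g=0\}$. Since $g$ is integer valued, $c$ is also the halfspace $\sign(g^2-1/2)$. A $\poly(d)$-time learner, whose hypothesis can be evaluated in $\poly(d)$ time, thus runs within the time allowed by Assumption~\ref{as:lpn}. On uniform samples we cut it off at the same time bound.

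\head{Part 1.}
Let $Q_y$ be the distribution of $a$ conditioned on $b=y$. We can sample from it by rejection. For uniform samples, $Q_1=Q_{-1}$. For LPN samples,
\[
Q_{-1}=(1-\nu)\,\mathsf{Odd}+\nu\,\mathsf{Even}\qquad\text{and}\qquad Q_1=\nu\,\mathsf{Odd}+(1-\nu)\,\mathsf{Even}.
\]
Let $p=(1-\nu)\frac{\eta}{1-\eta}$, which lies in $[\nu,1/2]$. Let $\D=\alpha Q_{-1}+(1-\alpha)Q_1$, where $\alpha=\frac{p-\nu}{1-2\nu}$. For LPN samples, $\D=p\,\mathsf{Odd}+(1-p)\,\mathsf{Even}$.

We give the learner unlabeled examples from $\D$. Each labeled example is $(a,1)$ with $a\sim\D$ with probability $1-\eta$, and $(a,-1)$ with $a\sim Q_{-1}$ otherwise. For LPN samples, a malicious adversary can produce this distribution from $\D$ and $c$. It suffices to check that the distribution dominates $1-\eta$ times the clean one. This is immediate for the label $1$. For the label $-1$,
\[
\eta\,Q_{-1}\ \ge\ \eta(1-\nu)\,\mathsf{Odd}\ =\ (1-\eta)\,p\,\mathsf{Odd}\ \ge\ (1-\eta)\,\one[c=-1]\cdot\D.
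\]
Let $h$ be the learner's hypothesis. Let $u_{\mathrm o}$ and $u_{\mathrm e}$ be the probabilities that $h$ outputs $-1$ under $\mathsf{Odd}$ and $\mathsf{Even}$. Since $p\le1-p$, the error of $h$ is at least
\[
(1-p)\,u_{\mathrm e}+p\,(1-u_{\mathrm o}-\nu)\ \ge\ \frac{\eta}{1-\eta}\,(1-\nu)\big(1-\nu-(u_{\mathrm o}-u_{\mathrm e})\big).
\]
If this is at most $(1-\gamma)\frac{\eta}{1-\eta}$, then $u_{\mathrm o}-u_{\mathrm e}\ge\gamma-2\nu\ge\gamma/2$. Consequently,
\[
\Pr_{Q_{-1}}[h=-1]-\Pr_{Q_1}[h=-1]=(1-2\nu)(u_{\mathrm o}-u_{\mathrm e})\ \ge\ \gamma/4.
\]
For uniform samples the left side is $0$. Estimating it from fresh samples distinguishes the two cases with advantage more than $1/2$.

\head{Parts 2 and 3.}
Give the learner the samples $(a,b)$ themselves. For LPN samples, $\Pr[b\ne c(a)]\le2\nu\le\eta$. This is an instance of $\eta$-agnostic noise over the embedded uniform distribution, which is explicit and efficiently samplable. It is also an instance of $\eta$-malicious noise, with $\D$ the distribution of $a$ conditioned on $b=c(a)$. In either view, a hypothesis with error $\frac12-\gamma$ satisfies
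\[
\Pr[h(a)\ne b]\le\frac12-\gamma+2\nu\le\frac12-\frac\gamma2.
\]
For uniform samples this probability is exactly $1/2$, so fresh samples again distinguish the two cases. \qed

\begin{remark}[Quasi-polynomial hardness]\label{rem:time}
The reduction has $\log d=O(\sqrt k\log k)$. If LPN requires time $2^{k^{1-o(1)}}$, then Theorem~\ref{thm:lb} holds for learners running in time $d^{(\log d)^{1-a}}$, for every constant $a>0$.
\end{remark}

\begin{thebibliography}{CDFSS99}
\small

\bibitem[ABL17]{ABL17} P.~Awasthi, M.-F.~Balcan, and P.~M.~Long. The power of localization for efficiently learning linear separators with noise. \emph{J.~ACM}, 63(6), 2017.

\bibitem[BFKV98]{BFKV98} A.~Blum, A.~Frieze, R.~Kannan, and S.~Vempala. A polynomial-time algorithm for learning noisy linear threshold functions. \emph{Algorithmica}, 22, 1998.

\bibitem[BHMS26]{BHMS26} G.~Blanc, Y.~Huang, T.~Malkin, and R.~A.~Servedio. Is nasty noise actually harder than malicious noise? In \emph{SODA}, 2026.

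\bibitem[BKW03]{BKW03} A.~Blum, A.~Kalai, and H.~Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. \emph{J.~ACM}, 50(4), 2003.

\bibitem[Bla26]{Bla26} G.~Blanc. Robust learning with optimal error. arXiv:2604.02555, 2026.

\bibitem[BRS95]{BRS95} R.~Beigel, N.~Reingold, and D.~Spielman. PP is closed under intersection. \emph{J.~Comput.\ Syst.\ Sci.}, 50(2), 1995.

\bibitem[Byl94]{Byl94} T.~Bylander. Learning linear threshold functions in the presence of classification noise. In \emph{COLT}, 1994.

\bibitem[CDFSS99]{CDFSS99} N.~Cesa-Bianchi, E.~Dichterman, P.~Fischer, E.~Shamir, and H.~U.~Simon. Sample-efficient strategies for learning in the presence of noise. \emph{J.~ACM}, 46(5), 1999.

\bibitem[CKSV25]{CKSV25} G.~Chandrasekaran, A.~R.~Klivans, K.~Stavropoulos, and A.~Vasilyan. A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube. arXiv:2511.07244, 2025.

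\bibitem[Dan16]{Dan16} A.~Daniely. Complexity theoretic limitations on learning halfspaces. In \emph{STOC}, 2016.

\bibitem[DGT19]{DGT19} I.~Diakonikolas, T.~Gouleakis, and C.~Tzamos. Distribution-independent PAC learning of halfspaces with Massart noise. In \emph{NeurIPS}, 2019.

\bibitem[DK22]{DK22} I.~Diakonikolas and D.~M.~Kane. Near-optimal statistical query hardness of learning halfspaces with Massart noise. In \emph{COLT}, 2022.

\bibitem[DKMR22]{DKMR22} I.~Diakonikolas, D.~M.~Kane, P.~Manurangsi, and L.~Ren. Cryptographic hardness of learning halfspaces with Massart noise. In \emph{NeurIPS}, 2022.

\bibitem[DKS18]{DKS18} I.~Diakonikolas, D.~M.~Kane, and A.~Stewart. Learning geometric concepts with nasty noise. In \emph{STOC}, 2018.

\bibitem[DKT21]{DKT21} I.~Diakonikolas, D.~M.~Kane, and C.~Tzamos. Forster decomposition and learning halfspaces with noise. In \emph{NeurIPS}, 2021.

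\bibitem[DTK23]{DTK23} I.~Diakonikolas, C.~Tzamos, and D.~M.~Kane. A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning. In \emph{STOC}, 2023. arXiv:2212.03008.

\bibitem[For02]{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J.~Comput.\ Syst.\ Sci.}, 65(4), 2002.

\bibitem[GJ95]{GJ95} P.~W.~Goldberg and M.~R.~Jerrum. Bounding the Vapnik--Chervonenkis dimension of concept classes parameterized by real numbers. \emph{Machine Learning}, 18, 1995.

\bibitem[KL93]{KL93} M.~Kearns and M.~Li. Learning in the presence of malicious errors. \emph{SIAM J.~Comput.}, 22(4), 1993.

\bibitem[KLS09]{KLS09} A.~R.~Klivans, P.~M.~Long, and R.~A.~Servedio. Learning halfspaces with malicious noise. \emph{JMLR}, 10, 2009.

\bibitem[KS08]{KS08} A.~R.~Klivans and R.~A.~Servedio. Learning intersections of halfspaces with a margin. \emph{J.~Comput.\ Syst.\ Sci.}, 74(1), 2008.

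\bibitem[KSTV25]{KSTV25} A.~R.~Klivans, K.~Stavropoulos, K.~Tian, and A.~Vasilyan. The power of iterative filtering for supervised learning with (heavy) contamination. In \emph{NeurIPS}, 2025.

\bibitem[KSTV26]{KSTV26} A.~R.~Klivans, K.~Stavropoulos, S.~Tikhonov, and A.~Vasilyan. Efficient robust learning at the information-theoretic limit. arXiv:2609.17655, 2026.

\bibitem[LS11]{LS11} P.~M.~Long and R.~A.~Servedio. Learning large-margin halfspaces with more malicious noise. In \emph{NIPS}, 2011.

\bibitem[New64]{New64} D.~J.~Newman. Rational approximation to $|x|$. \emph{Michigan Math.\ J.}, 11, 1964.

\bibitem[NT22]{NT22} R.~Nasser and S.~Tiegel. Optimal SQ lower bounds for learning halfspaces with Massart noise. In \emph{COLT}, 2022.

\bibitem[Riv87]{Riv87} R.~L.~Rivest. Learning decision lists. \emph{Machine Learning}, 2(3), 1987.

\bibitem[Ser03]{Ser03} R.~A.~Servedio. Smooth boosting and learning with malicious noise. \emph{JMLR}, 4, 2003.

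\bibitem[Ser25]{Ser25} R.~A.~Servedio. The probably approximately correct learning model in computational learning theory. arXiv:2511.08791, 2025.

\bibitem[Val85]{Val85} L.~G.~Valiant. Learning disjunctions of conjunctions. In \emph{IJCAI}, 1985.

\end{thebibliography}

\end{document}
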